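\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem*{definition*}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Thin}{Thin}
\DeclareMathOperator{\Fr}{Fr}
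\DeclareMathOperator{\Gr}{Gr}

\title{On Benjamini--Schramm limits of irreducible lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a higher rank semisimple group over local fields of characteristic zero, Benjamini--Schramm convergence holds along all sequences of pairwise non-conjugate irreducible lattices, congruence or not. For congruence lattices in any rank it holds with a power saving, up to a radius logarithmic in the volume, as conjectured by Fraczyk, Hurtado and Raimbault. Along the way we prove the Stuck--Zimmer conjecture.
\end{abstract}

\maketitle

\section{Introduction}

We work with \emph{semisimple analytic groups} in the sense of Levit \cite{Le}. Such a group is a finite product $G=\prod_{i\in I}G_i$ with $G_i=\GG_i(k_i)$, where $k_i$ is a local field of characteristic zero and the linear group $\GG_i$ is connected, simply connected, $k_i$-isotropic and almost $k_i$-simple. By restriction of scalars we may and do take each $\GG_i$ absolutely almost simple.

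Fix a Haar measure on $G$ and a norm on each Lie algebra $\mathfrak g_i$. Put
$$|g|=\max_{i\in I}\log\max\{\|\Ad g_i\|,\|\Ad g_i^{-1}\|\},\qquad B_R=\{g\in G:|g|\le R\}.$$
Given a lattice $\Gamma$, write $\eta$ for the invariant probability measure on $G/\Gamma$ and
$$\Thin_R(\Gamma)=\{g\Gamma\;:\;g\Gamma g^{-1}\cap B_R\not\subset Z(G)\}.$$

\begin{definition*}
Lattices $\Gamma_m$ form a \emph{weakly central} sequence if $\eta(\Thin_R(\Gamma_m))\to0$ for every $R\geq 0$.
\end{definition*}

The main theorem of \cite{Le} says that pairwise non-conjugate congruence lattices form a weakly central sequence when $|I|\ge2$. We strengthen it in two ways. The first removes the congruence hypothesis.

\begin{theorem}\label{thm:all}
If $|I|\ge2$ then any sequence of pairwise non-conjugate irreducible lattices in $G$ is weakly central.
\end{theorem}

The second removes the hypothesis on $I$ and gives a rate.

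\begin{theorem}\label{thm:rate}
For every semisimple analytic group $G$ there is $c>0$ such that
$$\eta(\Thin_R(\Gamma))\le e^{R+1}\vol(G/\Gamma)^{-c}$$
for every congruence lattice $\Gamma$ in $G$ and every $R\ge0$.
\end{theorem}

Congruence lattices are defined in \S\ref{sec:density}. They may be non-uniform and have torsion, and $c$ does not depend on the number field.

The analogue of Theorem \ref{thm:all} for simple groups of higher rank is in \cite{7S,GL}. If all the fields $k_i$ are Archimedean, Theorem \ref{thm:all} can also be deduced from \cite{Le} and the recent work of Machado and Yifrach \cite{MY}. A typical new case is that of finite index subgroups of a quaternionic lattice in $\mathrm{SL}_2(\QQ_p)\times\mathrm{SL}_2(\QQ_q)$, where the congruence subgroup problem is open. We obtain no rate for general non-congruence lattices.

\subsection*{Benjamini--Schramm convergence}

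Let $X$ be the product of the symmetric spaces and buildings of the groups $G_i$. For $M=\Gamma\backslash X$ let $M_{\le R}$ be the image of the set of points that some non-central element of $\Gamma$ moves by at most $2R$. Benjamini--Schramm convergence to $X$ means that the relative volume of $M_{\le R}$ tends to zero for each $R$. By the Cartan decomposition this relative volume is at most $\eta(\Thin_{C(R+1)}(\Gamma))$ for some $C=C(G)$. So Theorem \ref{thm:rate} gives the following.

\begin{cor}\label{cor:geom}
There is $\alpha=\alpha(G)>0$ such that every congruence orbifold $M=\Gamma\backslash X$ of sufficiently large volume satisfies
$$\vol\left(M_{\le\alpha\log\vol(M)}\right)\le\vol(M)^{1-\alpha}.$$
\end{cor}

For connected Lie groups this is the conjecture of Fraczyk, Hurtado and Raimbault \cite[\S1]{FHR2}. (In that case the orbifolds of small volume, which are finite in number \cite{BP}, can be included by decreasing $\alpha$.) Only the constants can be improved. Indeed, a ball of radius $C\log\vol(M)$ is too large to embed in $M$, and the modular curve of $\Gamma_1(p)$ has area of order $p^2$ and $(p-1)/2$ cusps of width one. Cyclic covers of a closed surface show that the congruence hypothesis is needed in rank one.

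For congruence lattices in Lie groups, convergence without a rate is proved in \cite{FHR2}. The best general estimate so far \cite[Theorem D]{FHR1} has the degree of the trace field in place of $\log\vol(M)$, both in the radius and in the exponent of the saving. Power savings were known inside a fixed arithmetic lattice \cite[Theorem 1.12]{7S}, \cite{FL}, and for torsion-free congruence lattices in $\mathrm{PGL}_2(\RR)$ and $\mathrm{PGL}_2(\CC)$ \cite{Fr}; see also \cite{Ra}. A much slower rate, valid for all lattices in a simple Lie group of higher rank, is obtained in \cite{GMSY}.

\subsection*{On properties $(T)$ and $(\tau)$}

The proof of Theorem \ref{thm:rate} uses neither of these properties, nor the trace formula. We show that if the thin part is large, then at many points the short elements of $\Gamma$ generate a Zariski dense subgroup. Such generating tuples are determined by their traces, which are algebraic numbers of small height. So there are few of them, and this bounds the covolume.

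\subsection*{Dense projections and essentially transitive actions}

The main ingredient of Theorem \ref{thm:all} is the following general result.

\begin{theorem}\label{thm:transitive}
Let $G=G_1\times\cdots\times G_r$ with $r\ge2$, where each $G_i$ is a second countable locally compact group generated by finitely many compact subgroups. Let $Y$ be a standard Borel $G$-space with an ergodic invariant probability measure $\mu$. If almost every stabilizer projects densely to each $G_i$, then $\mu$ is carried by a single orbit.
\end{theorem}

Using stabilizers to transfer information between the factors is an idea of Margulis \cite[Chapter IV]{Ma}, developed further in \cite{BGL,MY}. We combine it with a telescoping inequality to show that a random walk converges in total variation.

\subsection*{An application --- the Stuck--Zimmer conjecture}

An action is \emph{irreducible} if every simple factor acts ergodically.

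\begin{cor}\label{cor:SZ}
Let $G$ be a connected semisimple Lie group with finite center, no compact factors and real rank at least two, or a semisimple analytic group with $|I|\ge2$. Then every irreducible probability measure preserving action of $G$ is essentially transitive or has almost surely central stabilizers.
\end{cor}

For Lie groups this was proved by Stuck and Zimmer \cite{SZ} under property $(T)$, and in \cite{Cr,HT} when one factor has property $(T)$. It is proved in \cite{BGL} under a stronger irreducibility assumption, and in \cite{MY} when one factor is locally isomorphic to $\mathrm{SL}_2(\RR)$ or the action is induced from an irreducible lattice.

\section{Arithmetic lattices and Zariski density}\label{sec:density}

Until the end of \S\ref{sec:congruence} the letter $C$ denotes a positive constant that depends only on $G$ and may change at each occurrence. The function $|\cdot|$ is symmetric and subadditive, and $\vol(B_R)\le e^{C(R+1)}$.

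\subsection*{Congruence lattices}

Let $F$ be a number field of degree $d$ and $\HH$ a simply connected absolutely almost simple $F$-group, with Lie algebra $\hh$ of dimension $n$. Let $S$ be a finite set of places such that $\HH(F_v)$ is compact for all Archimedean $v\notin S$. Suppose that the pairs $(F_v,\HH)$, $v\in S$, are identified with the pairs $(k_i,\GG_i)$, so that $\HH(F)\subset G$. Note that $n$ depends only on $G$. Let $\OO$ be the ring of elements of $F$ that are integral at all finite places outside $S$.

Consider the groups $\HH(F)\cap U$, where $U$ is a compact open subgroup of the restricted product of the $\HH(F_v)$ over the finite places $v\notin S$.

\begin{definition*}
A lattice in $G$ is \emph{arithmetic} if it is commensurable with such a group for some $F,\HH,S$. It is a \emph{congruence lattice} if it contains such a group.
\end{definition*}

Let $\Gamma$ be arithmetic. Each $\gamma\in\Gamma$ conjugates a Zariski dense subgroup of $\HH(F)$ into $\HH(F)$. Hence its components $\Ad\gamma_i$ come from a single $F$-rational automorphism $\Ad\gamma\in\Aut(\hh)$. A finite index subgroup of $\Ad\Gamma$ preserves an $\OO$-lattice in $\hh$, so $\Ad\Gamma$ itself preserves an $\OO$-lattice $\LL$. Therefore $\Gamma$ is contained in the congruence lattice
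\begin{equation}\label{eq:Lambda}
\Lambda=\{g\in G\;:\;\Ad g\in\Aut(\hh),\ \Ad(g)\LL=\LL\}.
\end{equation}
Conjugation and the commutator map factor through the adjoint group over $F$. So $\Lambda$ acts on $\HH$ by $F$-automorphisms, and $\Lambda_0=\Lambda\cap\HH(F)$ is a normal subgroup containing $[\Lambda,\Lambda]$.

\subsection*{A uniform spectral gap}

Let $\Gr_i$ be the compact space of proper non-zero subspaces of $\mathfrak g_i$, regarded as a vector space over the closure of $\QQ$ in $k_i$. By Furstenberg's lemma, in the form given in \cite{Sh}, a $G_i$-invariant probability measure on $\Gr_i$ is carried by fixed points. These would be ideals, so
\begin{equation}\label{eq:Furst}
\text{$\Gr_i$ carries no $G_i$-invariant probability measure.}
\end{equation}
Fix an index $1\in I$. Call a subgroup of $G$ \emph{Zariski dense} if its projection to $\GG_1$ is. Fix a symmetric probability measure $\nu$ on $G$ with a continuous density that is supported in some $B_b$ and is positive on a generating identity neighborhood.

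\begin{lemma}\label{lem:gap}
There is $\beta<1$ such that convolution by $\nu$ has norm at most $\beta$ on $L^2(G/\Delta)$ for every discrete subgroup $\Delta$ that is not Zariski dense.
\end{lemma}

\begin{proof}
Every such $\Delta$ preserves a probability measure $\theta_\Delta$ on $\Gr_1$. Indeed, either its projection to $G_1$ is finite, or the Lie algebra of the Zariski closure of this projection is a fixed point. If the lemma fails, there are asymptotically invariant unit vectors $f_m\in L^2(G/\Delta_m)$, see \cite[G.4.2]{BHV}. Any accumulation point of the measures $\int|f_m(g\Delta_m)|^2\,g_*\theta_{\Delta_m}\,d(g\Delta_m)$ contradicts \eqref{eq:Furst}.
\end{proof}

\subsection*{Frames}

By Jordan's theorem, the irreducible representations of finite subgroups of $\mathrm{GL}_n$ in characteristic zero have bounded dimension. Let $\rho'$ be an irreducible representation of the adjoint group of $\GG_1$ over $\overline{k_1}$ whose dimension exceeds both this bound and $n$. Put $\rho=1\oplus\Ad\oplus\rho'$ and $N=1+n^2+(\dim\rho')^2$.

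For a subgroup $\Delta$ of an arithmetic lattice $\Gamma$, let $A(\Delta)$ be the linear span of $\rho(\Delta)$. This algebra has the following properties.
\begin{itemize}
\item $\dim A(\Delta)=1$ if and only if $\Delta$ is central.
\item $\dim A(\Delta)=N$ if and only if $\Delta$ is Zariski dense. One direction is Burnside's theorem. Conversely, if the dimension is $N$ then $\rho'$ and $\Ad$ are irreducible on $\Delta$. The first fact makes $\Ad\Delta$ infinite. The second then makes the Lie algebra of its Zariski closure everything.
\item If $1<\dim A(\Delta)<N$ then the normalizer of $A(\Delta)$ in $\Gamma$ is not Zariski dense. Otherwise $\rho^{-1}(A(\Delta))$ would be a proper non-central normal algebraic subgroup of $\GG_1$.
\end{itemize}

\begin{definition*}
An \emph{$L$-frame at $g\in G$} is a tuple $\gamma_1,\dots,\gamma_N\in\HH(F)\cap g^{-1}B_Lg$ generating a Zariski dense subgroup, such that the first $n^2$ of the operators $u_j=1-\Ad\gamma_j$ form a basis of $\End(\hh)$. We write $\Fr_L(\Gamma)$ for the set of points $g\Gamma$ such that $\Gamma$ contains an $L$-frame at $g$.
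\end{definition*}

The next proposition is a quantitative form of the Borel density theorem for invariant random subgroups \cite{7S,GL}. That theorem was applied to Benjamini--Schramm convergence of congruence lattices in \cite{FR,FHR2}.

\begin{prop}\label{prop:density}
For every arithmetic lattice $\Gamma$, every $R\ge0$ and every integer $t\ge1$,
$$\eta(\Thin_R(\Gamma))\le C\beta^t+C\eta(\Fr_{C(R+t)}(\Gamma)).$$
\end{prop}

\begin{proof}
Put $A_L(g)=A(\langle\Gamma\cap g^{-1}B_Lg\rangle)$. Its dimension $a_L$ is a Borel function on $G/\Gamma$, and $A_L(g)\subset A_{L+2|h|}(hg)$. Let $p_j(L)=\eta\{a_L\ge j\}$. We claim that
\begin{equation}\label{eq:step}
p_j(L)\le\beta^t+2p_{j+1}(L+2bt)\qquad(1<j<N).
\end{equation}

Let $\mathcal A$ be the countable set of $j$-dimensional algebras $A(\Delta)$ with $\Delta\le\Gamma$. The space $W=G\times_\Gamma\mathcal A$ covers $G/\Gamma$, and we lift $\eta$ to it locally. It is a disjoint union of quotients of $G$ by normalizers of members of $\mathcal A$. By Lemma \ref{lem:gap}, $\nu$ has norm at most $\beta$ on $L^2(W)$.

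Lift the set $\{a_L=j\}$ to a subset $W_0\subset W$ by $g\Gamma\mapsto[g,A_L(g)]$, and let $\phi=\nu^{*t}*1_{W_0}$. Then $\int\phi=\eta\{a_L=j\}$ and $\|\phi\|_2\le\beta^t$. The sum of $\phi$ over any fiber is at most one. So the part of $W$ above $\{a_{L+2bt}>j\}$ contributes at most $p_{j+1}(L+2bt)$ to $\int\phi$. If $\phi([g,A])>0$ then $A\subset A_{L+2bt}(g)$. So above $\{a_{L+2bt}\le j\}$ the function $\phi$ is non-zero at no more than one point of each fiber. By Cauchy--Schwarz this part contributes at most $\beta^t$. Adding $p_{j+1}(L)$ gives \eqref{eq:step}.

Iterating \eqref{eq:step}, we get
$$\eta(\Thin_R(\Gamma))=p_2(R)\le2^N(\beta^t+p_N(L)),\qquad L=R+2Nbt.$$
It remains to find a $CL$-frame at $g$ when $\Sigma=\Gamma\cap g^{-1}B_Lg$ generates a Zariski dense subgroup. Some commutator $\gamma$ of two elements of $\Sigma$ is non-central. Let $\Sigma_j=\{s\gamma^{\pm1}s^{-1}:s\in\Sigma^j\}\subset\HH(F)$. For some $j\le N$ we have $A(\langle\Sigma_j\rangle)=A(\langle\Sigma_{j+1}\rangle)$. This algebra is normalized by $\Sigma$, so it has dimension $N$. It has a basis $\rho(\gamma_1),\dots,\rho(\gamma_N)$ given by words of length at most $N$ in $\Sigma_j$. Since $\rho$ contains $1\oplus\Ad$, the operators $1-\Ad\gamma_l$ span $\End(\hh)$. After reordering, the $\gamma_l$ form the required frame.
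\end{proof}

\section{Counting frames}\label{sec:count}

Let $\Lambda$ be as in \eqref{eq:Lambda} and let $L\ge1$. As in the arithmetic Margulis lemma of \cite{FHR1}, we control the degree $d$ by the height gap theorem \cite{Br}. For a finite set $\Sigma\subset\mathrm{GL}_n(F)$ let
$$h(\Sigma)=\frac1d\sum_v[F_v:\QQ_v]\log^+\max_{x\in\Sigma}\|x\|_v,$$
where the operator norms come from the absolute values extending those of $\QQ$.

\begin{atheorem}[Breuillard]\label{thm:Br}
There is $\varepsilon(n)>0$ such that $\lim_m h(\Sigma^m)/m\ge\varepsilon(n)$ whenever $\Sigma$ generates a group that is not virtually solvable.
\end{atheorem}

\begin{lemma}\label{lem:size}
Suppose that $\Lambda$ contains an $L$-frame, and let $\delta=\det(\tr u_iu_j)_{i,j\le n^2}$.
\begin{enumerate}
\item $d\le CL$.
\item The traces $\tr\Ad\gamma$ of all elements $\gamma\in\Lambda$ that are conjugate in $G$ into $B_{3L}$ take at most $e^{CL}$ values.
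\item $\delta$ is a non-zero element of $\OO$ with $|\OO/\delta\OO|\le e^{CL}$ and $|\delta|_v\ge e^{-CL}$ for $v\in S$.
\item $\delta\End(\LL)\subset\bigoplus_{j\le n^2}\OO u_j\subset\End(\LL)$.
\end{enumerate}
\end{lemma}

Here and below $|\cdot|_v$ is normalized so that the product formula holds.

\begin{proof}
Let $\Sigma$ be the image of the frame under $\Ad$, written in some basis of $\hh$. The group $\Ad\Lambda$ is bounded at every $v\notin S$ and integral at almost every $v$. So $h(\Sigma^m)\le CLm/d+O(1)$ as $m\to\infty$, and Theorem \ref{thm:Br} gives (1).

The traces in (2) lie in $\OO$. They are bounded by $e^{CL}$ at $v\in S$ and by $n$ at the remaining Archimedean places. The region so described is covered by $C^de^{CL}$ boxes of diameter less than one at each of these places. By the product formula a box contains at most one element of $\OO$. This gives (2).

The trace form is non-degenerate, so $\delta\ne0$. We have $|\delta|_v\le e^{CL}$ for $v\in S$ and $|\delta|_v\le C$ at the remaining Archimedean places. The product of these numbers is $|\OO/\delta\OO|\ge1$, which gives (3). Finally (4) is Cramer's rule, as elements of $\End(\LL)$ have trace in $\OO$.
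\end{proof}

\begin{prop}\label{prop:count}
We have $\vol(\Fr_L(\Lambda))\le e^{CL}$. Moreover $\Lambda$ contains at most $e^{CL}$ $L$-frames at any given $g\in G$.
\end{prop}

\begin{proof}
Suppose that $(\gamma_j)$ is an $L$-frame at $g$ in $\Lambda$. An element $\gamma\in\Lambda\cap g^{-1}B_Lg$ is determined modulo $Z(G)$ by the traces of $\Ad\gamma$ and of the $\Ad(\gamma_j\gamma)$. So Lemma \ref{lem:size}(2) gives the second assertion.

The \emph{type} of an $L$-frame in $\Lambda$ consists of the traces of all products of at most three of the $\Ad\gamma_j$, together with the module of coordinates of $\End(\LL)$ in the basis $u_1,\dots,u_{n^2}$. The traces determine $\delta$. The module corresponds to a submodule of $(\OO/\delta\OO)^{n^2}$, and every such submodule is generated by $n^2$ elements. By Lemma \ref{lem:size} there are at most $e^{CL}$ types.

Let $(\gamma_j)$ and $(\gamma'_j)$ have the same type. Let $\sigma$ be the linear automorphism of $\End(\hh)$ with $\sigma(u_j)=u'_j$ for $j\le n^2$. The traces determine the structure constants of these bases and the coordinates of the remaining $u_j$. So $\sigma$ is an algebra automorphism with $\sigma(\Ad\gamma_j)=\Ad\gamma_j'$ for all $j$, and it preserves $\End(\LL)$. By Zariski density $\sigma$ preserves the algebraic group $\Ad\HH$, hence its Lie algebra $\ad\hh$. Thus it induces some $\tau\in\Aut(\hh)$. As $\ad\hh$ generates $\End(\hh)$, the map $\sigma$ is conjugation by $\tau$.

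The lattice $\tau\LL$ is stable under $\End(\LL)$, so it equals $\mathfrak b\LL$ for a fractional ideal $\mathfrak b$. Since $\det\tau=\pm1$ we get $\tau\LL=\LL$. The index of $\Ad\Lambda$ in the stabilizer of $\LL$ in $\Aut(\hh)$ is at most the finite index of $\Ad G$ in $\prod_i\Aut(\mathfrak g_i)$. We conclude that the $L$-frames in $\Lambda$, at all points together, fall into at most $e^{CL}$ conjugacy classes under $\Lambda$.

Finally suppose that one tuple is an $L$-frame both at $g$ and at $hg$. The conjugates of $u_1,\dots,u_{n^2}$ by $\Ad g_i$ have norm at most $2e^L$ and Gram determinant $\delta$. By Cramer's rule and Lemma \ref{lem:size}(3), every element of the unit ball of $\End(\mathfrak g_i)$ is a combination of them with coefficients at most $e^{CL}$. Their conjugates by $\Ad h_i$ again have norm at most $2e^L$. So conjugation by $\Ad h_i$ has norm at most $e^{CL}$, that is $\|\Ad h_i\|\|\Ad h_i^{-1}\|\le e^{CL}$. Both factors are at least one, so $|h|\le CL$. Thus $\Fr_L(\Lambda)$ is covered by the images of $e^{CL}$ sets of the form $B_{CL}\,g$.
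\end{proof}

\section{Congruence subgroups and a proof of Theorem \ref{thm:rate}}\label{sec:congruence}

In the three lemmas below we assume that $L\ge1$, that $\vol(G/\Lambda)\le e^L$, and that $\Lambda$ contains an $L$-frame $(\gamma_j)$, with $u_j$ and $\delta$ as above.

Let $\mathbf Z$ be the center of $\HH$ and let $z$ be six times its order. For a finite place $v\notin S$ let $\OO_v$, $\pi_v$ and $q_v$ be the valuation ring, a uniformizer and the order of the residue field. Let $K_v$ be the stabilizer in $\HH(F_v)$ of $\LL_v=\LL\otimes\OO_v$. Put $K=\prod_vK_v$, so that $\Lambda_0=\HH(F)\cap K$. Let $T_0$ be the set of finite places $v\notin S$ dividing $z\delta$. By Lemma \ref{lem:size},
\begin{equation}\label{eq:T0}
\prod_{v\in T_0}q_v\le|\OO/z\delta\OO|\le e^{CL}.
\end{equation}

\begin{lemma}\label{lem:hyper}
For finite $v\notin S\cup T_0$ we have $K_v=\mathcal H_v(\OO_v)$ for a semisimple model $\mathcal H_v$ of $\HH$ over $\OO_v$ whose Lie algebra is a multiple of $\LL_v$. Moreover $\Ad\Lambda\subset\mathcal H_v^{\mathrm{ad}}(\OO_v)$.
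\end{lemma}

\begin{proof}
The compact group $K_v$ lies in a parahoric subgroup $\mathcal H_v(\OO_v)$, where $\mathcal H_v$ is a smooth model with connected fibers \cite{Ti}. The Lie algebra of $\mathcal H_v$ is stable under the $u_j$, which span $\End(\LL_v)$. So it is a multiple of $\LL_v$, and $K_v=\mathcal H_v(\OO_v)$. For the same reason the special fiber acts absolutely irreducibly on its Lie algebra. Hence it is not unipotent, and the Lie algebra of its unipotent radical is zero. So $\mathcal H_v$ is semisimple. The hyperspecial subgroup $\mathcal H_v^{\mathrm{ad}}(\OO_v)$ is maximal compact, so it is the whole stabilizer of $\LL_v$ in the adjoint group.
\end{proof}

\subsection*{The discriminant}

Let $D_F$ be the absolute value of the discriminant of $F$. In the volume formula \cite[Theorem 3.7]{Pr} the Tamagawa number is one, while the relative discriminant and the Euler factors outside $S$ are at least one. The formula therefore has the following consequence.

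\begin{atheorem}[Prasad]\label{thm:Pr}
$\vol(G/\Lambda_0)\ge C^{-d}D_F^{n/2}$.
\end{atheorem}

The next argument follows Borel and Prasad \cite{BP}.

\begin{lemma}\label{lem:disc}
Both $D_F$ and $[\Lambda:\Lambda_0]$ are at most $e^{CL}$.
\end{lemma}

\begin{proof}
Let $E/F$ be the smallest Galois extension over which $\HH$ is an inner form. Over $E$ we have $\mathbf Z\cong\mu_a^l$, where $l=2$ in type $D_{2m}$ and $l=1$ otherwise. The product $l[E:F]$ equals $1$ in type $A_1$. It is at most $12$ in type $D_{2m}$, where $n\ge28$, and at most $2$ in the other types, where $n\ge8$. In all cases $l[E:F]\le(n-1)/2$.

The connecting homomorphism $\Lambda\to H^1(F,\mathbf Z)$ has kernel $\Lambda_0Z(G)$. Restriction to $H^1(E,\mathbf Z)=(E^\times/E^{\times a})^l$ has kernel of order at most $C$. For finite $v\notin S\cup T_0$ the isogeny $\mathcal H_v\to\mathcal H_v^{\mathrm{ad}}$ is \'etale. By Lemma \ref{lem:hyper} the classes coming from $\Lambda$ are unramified at such $v$, so their valuations above $v$ are divisible by $a$. By \eqref{eq:T0} and Lemma \ref{lem:size}(1), at most $CL$ places of $E$ are Archimedean or lie above $S\cup T_0$. The unit theorem now gives $[\Lambda:\Lambda_0]\le e^{CL}h_E^l$, where $h_E$ is the class number.

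Every ideal class contains an ideal of norm at most $D_E^{1/2}$. Hence $h_E\le\zeta_E(2)D_E\le C^dD_E$. The extension $E/F$ is unramified at the finite places outside $S\cup T_0$, and its discriminant has exponent at most $6(1+\ord_v6)$ at any $v$. So $D_E\le e^{CL}D_F^{[E:F]}$. Altogether
$$[\Lambda:\Lambda_0]\le e^{CL}D_F^{(n-1)/2}.$$
On the other hand $C^{-d}D_F^{n/2}\le e^L[\Lambda:\Lambda_0]$ by Theorem \ref{thm:Pr}. Both bounds follow.
\end{proof}

\subsection*{Fixed points}

We need the following character estimate \cite{Gl1,Gl2}.

\begin{atheorem}[Gluck]\label{thm:Gl}
Let $Q$ be the group of $\mathbb F_q$-points of a simply connected absolutely almost simple $\mathbb F_q$-group. If $x\in Q$ is non-central and $\chi$ is a non-linear irreducible character, then $|\chi(x)|\le c_0q^{-1/2}\chi(1)$ for an absolute constant $c_0$.
\end{atheorem}

Fix $q_0$ such that for $q>q_0$ these groups are perfect and $c_0q^{-1/2}\le q^{-1/4}$. For a fixed group $\HH$, estimates like the following one appear in \cite[\S5]{7S} and \cite{FL}. The point here is uniformity in $F$ and $\HH$.

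\begin{lemma}\label{lem:fixed}
Let $\Gamma_0\le\Lambda_0$ be a congruence subgroup. If the common fixed points of the $\gamma_j$ make up a proportion at least $\varepsilon>0$ of $\Lambda_0/\Gamma_0$, then $[\Lambda_0:\Gamma_0]\le e^{CL}\varepsilon^{-C}$.
\end{lemma}

\begin{proof}
By strong approximation \cite[Theorem 7.12]{PR} we have $\Lambda_0/\Gamma_0=K/U$ for an open subgroup $U\le K$. We will define a normal subgroup $P$ of $K$ and bound the two factors of
$$[K:U]=[K:UP]\,[P:P\cap U].$$

\emph{The subgroup $P$.} Below $v$ is a finite place outside $S$, with residue characteristic $p$ and ramification index $r_v$ over $\QQ$. Let $T$ consist of $T_0$ and of the places with $q_v\le q_0$ or $r_v>1$. Put $m_v=1+r_v+\ord_v(z\delta)$ for $v\in T$ and $m_v=1$ otherwise. Then
\begin{equation}\label{eq:theta}
\theta_v:=|\pi_v|_v^{m_v}|p|_v^{-1/(p-1)}<|z\delta|_v\qquad\text{for all }v.
\end{equation}
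We have $\prod_vq_v^{r_v-1}\le D_F$ and $\prod_{q_v\le q_0}q_v\le(q_0!)^d$. With \eqref{eq:T0} and Lemma \ref{lem:disc} this gives
\begin{equation}\label{eq:T}
\prod_{v\in T}q_v^{m_v}\le e^{CL}.
\end{equation}

Give $\End(\hh_v)$ the operator norm with unit ball $\End(\LL_v)$, and identify $\hh_v$ with its algebra of derivations $\ad\hh_v$. Put
$$\pp_v=\{X\in\hh_v:\|X\|\le|\pi_v|_v^{m_v}\},\qquad\bar P_v=\{x\in\Aut(\hh_v):\|x-1\|\le|\pi_v|_v^{m_v}\}.$$
By \eqref{eq:theta} the map $\exp:\pp_v\to\bar P_v$ is a bijective isometry, so it matches the Haar probability measures. Also $\exp X=(\exp(X/z))^z$, and every $z$-th power in $\Aut(\hh_v)$ lies in $\Ad\HH(F_v)$. Hence $\bar P_v\subset\Ad K_v$.

For $v\in T$ let $P_v$ be the preimage of $\bar P_v$ in $K_v$. Its index is at most $q_v^{n^2m_v}$. For $v\notin T$ let $P_v$ be the kernel of the surjection $K_v\to Q_v=\mathcal H_v(\mathbb F_{q_v})$. It is a pro-$p$ group, and it maps isomorphically onto $\bar P_v$ since the center of $\mathcal H_v$ has order prime to $p$. Put $P=\prod P_v$ and $\bar P=\prod\bar P_v$. The kernel of $P\to\bar P$ is central and has order at most $z^{|T|}\le e^{CL}$. Enlarging $U$ does not decrease the proportion of fixed points, so we may assume that $U$ contains this kernel.

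\emph{The index $[K:UP]$.} By \eqref{eq:T} it suffices to bound the index of $UP\prod_{v\in T}K_v$. This group is the preimage of a subgroup $U'$ of a finite product $Q$ of groups $Q_v$ with $v\notin T$. For these places $u_1$ belongs to a basis of $\End(\LL_v)$, so $\gamma_1$ is non-central in $Q_v$. Let $\kappa=\prod\kappa_v$ be the uniform probability measure on the conjugacy class of $\gamma_1$ in $Q$. Then $\kappa(U')\ge\varepsilon$.

Take $k=8n+8$. By Fourier inversion and Theorem \ref{thm:Gl}, the density of $\kappa_v^{*k}$ with respect to the uniform measure is at most
$$1+\sum_{\chi\ne1}\chi(1)^2q_v^{-k/4}\le1+q_v^{2n-k/4}=1+q_v^{-2}.$$
So $\kappa^{*k}$ has density at most $\zeta_F(2)\le2^d$, and $\varepsilon^k\le\kappa^{*k}(U')\le2^d/[Q:U']$. This is the required bound.

\emph{The index $[P:P\cap U]$.} The fixed points make up a proportion at least $\varepsilon$ of some $P$-orbit in $K/U$. After conjugating $U$ we may assume that this is the orbit of the base point, and that the base point is fixed. Then all the $\gamma_j$ lie in $U$, and the set of $x\in P$ with $x\gamma_jx^{-1}\in U$ for all $j$ has measure at least $\varepsilon$. As in Serre's argument on commutators in pro-$p$ groups, consider the map
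$$\Psi:\bar P^{n^2}\to\bar P,\qquad\Psi(x_1,\dots,x_{n^2})=\prod_{j\le n^2}x_j\gamma_jx_j^{-1}\gamma_j^{-1}.$$
It sends a set of measure at least $\varepsilon^{n^2}$ into $\Ad(P\cap U)$. So it suffices to show that $\Psi$ pushes Haar measure to a measure of density at most $|\OO/\delta\OO|^n=\prod_v|\delta|_v^{-n}$. This can be checked one place at a time.

In exponential coordinates $\Psi$ becomes a map $\psi:\pp_v^{n^2}\to\pp_v$ with linear part $\ell(X)=\sum_ju_j(X_j)$. In the Campbell--Hausdorff series a monomial of degree $i$ has coefficient of absolute value at most $|p|_v^{-(i-1)/(p-1)}$. Hence $\psi-\ell$ is $\theta_v$-Lipschitz for the maximum norm. By Lemma \ref{lem:size}(4) we can write $\delta\cdot1=\sum_jc_ju_j$ with $c_j\in\OO$. Then $s(X)=(\delta^{-1}c_jX)_j$ is a right inverse of $\ell$ of norm at most $|\delta|_v^{-1}$, and
$$\psi=\ell\circ\left(\mathrm{id}+s\circ(\psi-\ell)\right).$$
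By \eqref{eq:theta} the map $s\circ(\psi-\ell)$ is a strict contraction fixing $0$. So the map in parentheses is an isometry of the compact ultrametric space $\pp_v^{n^2}$ into itself. It is therefore bijective and measure preserving. Thus $\psi$ pushes Haar measure to the Haar measure of the subgroup $\ell(\pp_v^{n^2})$. This subgroup contains $\delta\pp_v$, so its index in $\pp_v$ is at most $|\delta|_v^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\Gamma$ be a congruence lattice with $\varepsilon=\eta(\Thin_R(\Gamma))>0$. In Proposition \ref{prop:density} choose the least $t$ with $C\beta^t\le\varepsilon/2$. We obtain
$$\eta(\Fr_L(\Gamma))\ge e^{-L}\qquad\text{for some }1\le L\le C(1+R+\log(1/\varepsilon)).$$
Take $\Lambda\supset\Gamma$ as in \eqref{eq:Lambda}. The set $\Fr_L(\Gamma)$ lies above $\Fr_L(\Lambda)$. So Proposition \ref{prop:count} gives
$$\vol(G/\Lambda)\le e^L\vol(\Fr_L(\Lambda))\le e^{CL},$$
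and the preceding lemmas apply with $CL$ in place of $L$.

The set $\Fr_L(\Gamma)$ fills a proportion at least $e^{-L}$ of the fiber above some point $g\Lambda$. The condition $g\lambda\Gamma\in\Fr_L(\Gamma)$ says that the coset $\lambda\Gamma\in\Lambda/\Gamma$ is fixed by some $L$-frame at $g$ contained in $\Lambda$. By Proposition \ref{prop:count} a single frame fixes a proportion at least $e^{-CL}$ of $\Lambda/\Gamma$, and hence of some $\Lambda_0$-orbit in $\Lambda/\Gamma$. The stabilizers $\Lambda_0\cap\lambda\Gamma\lambda^{-1}$ are congruence subgroups. By Lemma \ref{lem:fixed} this orbit has at most $e^{CL}$ points.

All the $\Lambda_0$-orbits have the same size, and by Lemma \ref{lem:disc} there are at most $e^{CL}$ of them. Therefore
$$\vol(G/\Gamma)=[\Lambda:\Gamma]\vol(G/\Lambda)\le e^{CL}\le\left(e^{R+1}/\varepsilon\right)^C.$$
This is the theorem with $c=1/C$.
\end{proof}

\section{Random walks and Theorem \ref{thm:transitive}}\label{sec:walk}

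This section is independent of the previous ones. Let $G$ and $(Y,\mu)$ be as in Theorem \ref{thm:transitive}. By Varadarajan's theorem \cite[2.1.19]{Zi} we may assume that $Y$ is a compact metric space and that the action is continuous. All functions are real valued.

The groups $G_i$ are unimodular, being generated by compact subgroups. Choose a symmetric probability measure $\nu_i$ on $G_i$ whose density is continuous, compactly supported and positive on these subgroups. The operators $P_if(y)=\int f(gy)\,d\nu_i(g)$ commute. Put $P=P_1\cdots P_r$ and
$$\mathcal U_t=\{P^tf\;:\;f\in C(Y),\ \|f\|_\infty\le1\}.$$
These sets decrease with $t$ and are preserved by each $P_i$.

We single out the first factor, and write $G'=G_2\times\cdots\times G_r$ and $Q=P_2\cdots P_r$. Fix a symmetric relatively compact open set $\Omega\subset G_1$ containing $(\operatorname{supp}\nu_1)^2$. For a continuous function $\phi$ on $G_1$ let $[\phi]$ be its class in the Hilbert space $L^2(\Omega)/\RR$. For $u\in C(Y)$ and $y\in Y$ define $u_y(\xi)=u(\xi y)$ for $\xi\in G_1$. Let
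$$M_t(y)=\sup_{u\in\mathcal U_t}\|[u_y]\|.$$
The functions $M_t$ are bounded, lower semicontinuous and non-increasing in $t$.

Since $G'$ commutes with $G_1$, the vector $[(Qu)_y]$ is the $Q$-average of the vectors $[u_{hy}]$, $h\in G'$. Also $\mathcal U_{t+k}\subset Q^k\mathcal U_t$. Hence
$$E_{k,t}:=Q^kM_t-M_{t+k}\ge0.$$
Invariance of $\mu$ gives $\int E_{k,t}\,d\mu=\int(M_t-M_{t+k})\,d\mu$, and this telescopes in $t$. So almost every $y$ satisfies
\begin{equation}\label{eq:sum}
\sum_tE_{k,t}(y)<\infty\qquad\text{for all }k\ge1.
\end{equation}

\begin{prop}\label{prop:summable}
If $y$ satisfies \eqref{eq:sum} and $G_y$ projects densely to $G_1$, then $\sum_tM_t(y)<\infty$.
\end{prop}

\begin{proof}
Choose a dense sequence $\xi_0=e,\xi_1,\xi_2,\dots$ in the projection of $G_y$ to $G_1$. The points $y_j=\xi_jy$ lie in the orbit $G'y$, and $u_{y_j}=u_y(\cdot\,\xi_j)$. On any compact subset of $G'$, the measure defining $Q^k$ has density bounded away from zero once $k$ is large. So for each $m$ there are $k_m\ge2$ and $C_m\ge1$ with
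\begin{equation}\label{eq:harnack}
Q\psi(y_j)\le C_m\,Q^{k_m}\psi(y)\qquad\text{for all $j\le m$ and all Borel $\psi\ge0$.}
\end{equation}

Suppose that $\sum_tM_t(y)=\infty$. By \eqref{eq:sum}, for each $m\ge1$ there is $t=t_m\ge2$ such that $a_m=M_t(y)$ is positive and
\begin{equation}\label{eq:choice}
\sum_{j\le m}C_j\left(E_{k_j,t-1}(y)+E_{k_j,t-2}(y)\right)\le a_m/m.
\end{equation}
As $M_{t-2+k_j}\le M_t$, it follows that for $j\le m$
\begin{equation}\label{eq:bounded}
M_{t-1}(y_j)\le QM_{t-2}(y_j)\le C_jQ^{k_j}M_{t-2}(y)\le(C_j+1)a_m.
\end{equation}

\emph{An almost extremal function.} Write $k=k_m$. Choose $f\in\mathcal U_0$ and a unit vector $v_m$ with
$$\langle[(P^{t-1+k}f)_y],v_m\rangle\ge M_{t-1+k}(y)-\frac{a_m}{mC_m}.$$
Let $w=P^{t-1}P_1^kf\in\mathcal U_{t-1}$, so that $Q^kw=P^{t-1+k}f$. The function
$$\psi(x)=M_{t-1}(x)-\langle[w_x],v_m\rangle$$
is non-negative on $Y$, and $Q^k\psi(y)\le E_{k,t-1}(y)+a_m/(mC_m)$. By \eqref{eq:harnack} and \eqref{eq:choice} we get $Q\psi(y_j)\le2a_m/m$ for $j\le m$. The function $u=Qw$ belongs to $\mathcal U_t$. Hence for $j\le m$
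\begin{equation}\label{eq:aligned}
\|[u_{y_j}]\|\le M_t(y_j)\le QM_{t-1}(y_j)\le\langle[u_{y_j}],v_m\rangle+2a_m/m.
\end{equation}
Put $\phi_m=u_y/a_m$.

\emph{Passing to a limit.} We have $u=P_1u'$ for some $u'\in\mathcal U_{t-1}$. Thus $\phi_m(\xi)=\int\phi'_m(g\xi)\,d\nu_1(g)$, where $\phi'_m=u'_y/a_m$. By \eqref{eq:bounded}, for $m\ge j$ the function $\phi'_m$ is within distance $C_j+1$ of a constant in $L^2(\Omega\xi_j)$. The open sets $\Omega\xi_j$ cover $G_1$. Since $\Omega$ generates $G_1$ and the $\xi_j$ are dense, any two of these sets are joined by a finite chain of overlapping ones. So after subtracting a constant from $\phi'_m$, and the same constant from $\phi_m$, the sequence $\phi'_m$ is bounded in $L^2$ on every compact set. Then the $\phi_m$ are locally bounded and equicontinuous. Pass to a subsequence converging locally uniformly to a continuous function $\phi$.

The case $j=0$ of \eqref{eq:aligned} shows that $\|[\phi]\|=1$ and $v_m\to[\phi]$. The general case then gives
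$$\|[\phi(\cdot\,\xi)]\|\le\langle[\phi(\cdot\,\xi)],[\phi]\rangle$$
for $\xi=\xi_j$, and by continuity for all $\xi\in G_1$. This is the equality case of the Cauchy--Schwarz inequality. Therefore
\begin{equation}\label{eq:affine}
\phi(\omega\xi)=a(\xi)\phi(\omega)+b(\xi)\qquad(\omega\in\Omega,\ \xi\in G_1),
\end{equation}
where $a(\xi)=\|[\phi(\cdot\,\xi)]\|\ge0$ and $b$ are continuous, and $a(e)=1$.

\emph{The contradiction.} Let $K\subset\Omega$ be a compact subgroup. Take $\omega\in K$ in \eqref{eq:affine} and integrate over $\xi\in K$. The left side does not depend on $\omega$, and $\int_Ka>0$. So $\phi$ is constant on $K$. Now \eqref{eq:affine} gives $\phi(\omega\xi)=\phi(\xi)$ for all $\omega\in K$ and $\xi\in G_1$. Such subgroups $K$ generate $G_1$, so $\phi$ is constant. This contradicts $\|[\phi]\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transitive}]
Every $u\in\mathcal U_t$ with $t\ge1$ equals $P_1w$ for some $w\in\mathcal U_{t-1}$. The signed measure $\nu_1*\nu_1-\nu_1$ has total mass zero and a bounded density supported in $\Omega$. So for a fixed constant $C$
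$$|P_1u(y)-u(y)|=\left|\int w_y\,d(\nu_1*\nu_1-\nu_1)\right|\le CM_{t-1}(y).$$
By Proposition \ref{prop:summable} the right side is summable in $t$ for almost every $y$. The same applies to each factor $G_i$. Since $P-1=\sum_i(P_i-1)P_1\cdots P_{i-1}$, almost every $y$ satisfies
$$\sum_t\sup_{\|f\|_\infty\le1}|P^{t+1}f(y)-P^tf(y)|<\infty.$$
Thus the probability measures $f\mapsto P^tf(y)$ converge in total variation. They are carried by the orbit $Gy$, and so is their limit $\mu_y$.

A $P$-invariant vector in $L^2(Y,\mu)$ is $G$-invariant by strict convexity, hence constant. By the mean ergodic theorem, each $f\in C(Y)$ satisfies $\int f\,d\mu_y=\int f\,d\mu$ for almost every $y$. As $C(Y)$ is separable, $\mu=\mu_y$ for almost every $y$.
\end{proof}

Theorem \ref{thm:transitive} applies to the groups of Corollary \ref{cor:SZ}. A connected non-compact simple Lie group with finite center is generated by finitely many conjugates of a maximal compact subgroup, chosen so that their Lie algebras span. A non-Archimedean $G_i$ is compactly generated and has only central proper normal subgroups \cite[\S7.2]{PR}. So it is generated by finitely many conjugates of a compact open subgroup.

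\begin{proof}[Proof of Corollary \ref{cor:SZ}]
Simple Lie groups of higher rank are covered by \cite{SZ}. In the remaining cases we may pass to a finite cover and assume that $G$ is the direct product of at least two almost simple factors. We use a standard reduction, as in \cite{HT,MY}.

The closure of the projection of $G_y$ to $G_i$ does not change when $y$ is moved by another factor. By irreducibility it is almost surely a fixed normal subgroup of $G_i$. If it equals $G_i$ for every $i$, apply Theorem \ref{thm:transitive}. Otherwise it is central for some $i$. Then $G_i$ centralizes $G_y$, and ergodicity of $G_i$ shows that $G_y$ is almost surely a fixed normal subgroup of $G$. If this subgroup is not central it contains a simple factor. That factor acts both trivially and ergodically, so $\mu$ is a point mass.
\end{proof}

\section{Invariant random subgroups and a proof of Theorem \ref{thm:all}}

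Let $G$ be a semisimple analytic group with $|I|\ge2$. Its irreducible lattices are arithmetic \cite[Chapter IX]{Ma}. They are finitely generated and project densely to each $G_i$ \cite{PR}.

An \emph{invariant random subgroup} of a group is a conjugation invariant probability measure on its Chabauty space of closed subgroups. For real Lie groups the following statement is due to Machado and Yifrach \cite{MY}, and in the non-uniform case to Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL}.

\begin{prop}\label{prop:IRS}
An invariant random subgroup of an irreducible lattice $\Lambda\le G$ is almost surely central or of finite index.
\end{prop}

\begin{proof}
By \cite{AGV} and ergodic decomposition it suffices to treat the stabilizers $\Lambda_y$ of an ergodic probability measure preserving $\Lambda$-space $Y$. Suppose that a non-central element $\lambda$ fixes a set of positive measure. All its components $\lambda_i$ are non-central, since $\Ad\lambda$ is rational.

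Fix $i$ and let $H_y$ be the closure of the projection of $\Lambda_y$ to $G_i$. Its law is invariant under a dense subgroup of $G_i$, hence under $G_i$. So all conjugates of $\lambda_i$ lie in $H_y$ with the same positive probability. By Fubini's theorem, with positive probability $H_y$ contains $g\lambda_ig^{-1}$ for a set of $g$ of positive Haar measure. The centralizer of $\lambda_i$ is a null set, so such a group $H_y$ is uncountable. Its real or $p$-adic Lie algebra is then non-zero. By ergodicity this holds almost surely, and \eqref{eq:Furst} shows that $H_y$ is almost surely open.

If $k_i$ is Archimedean then $G_i$ is connected and $H_y=G_i$. Otherwise every proper open subgroup is compact, by a theorem of Tits \cite{Pr2}. There are countably many compact open subgroups and each has infinitely many conjugates, so they carry no mass. Again $H_y=G_i$ almost surely.

Theorem \ref{thm:transitive} now shows that the induced space $G\times_\Lambda Y$ is essentially transitive. Its stabilizers are conjugate to the groups $\Lambda_y$. So these are lattices in $G$ and have finite index in $\Lambda$.
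\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Suppose that pairwise non-conjugate irreducible lattices $\Gamma_m$ satisfy $\eta(\Thin_R(\Gamma_m))\ge\varepsilon>0$ for some $R$ and all $m$. By \eqref{eq:Lambda} each $\Gamma_m$ lies in a congruence lattice $\Lambda_m$, and $\eta(\Thin_R(\Lambda_m))\ge\varepsilon$ as well. By \cite[Theorem 1]{Le}, quoted in the introduction, the $\Lambda_m$ fall into finitely many conjugacy classes. (One can also use Theorem \ref{thm:rate} and the finiteness theorem of \cite{BP}.) So we may assume that the $\Gamma_m$ are distinct subgroups of one lattice $\Lambda$. As $\Lambda$ is finitely generated, $[\Lambda:\Gamma_m]\to\infty$.

Let $\mu_m$ be the uniform measure on the $\Lambda$-conjugates of $\Gamma_m$. Along a subsequence the $\mu_m$ converge to an invariant random subgroup $\mu$ of $\Lambda$. A finite index subgroup of $\Lambda$ is finitely generated, so the subgroups containing it form an open set. This set is $\mu_m$-null for large $m$, hence $\mu$-null. By Proposition \ref{prop:IRS} the measure $\mu$ is carried by central subgroups. Thus $\mu_m\{\Delta:\lambda\in\Delta\}\to0$ for every non-central $\lambda\in\Lambda$. The sets $\Lambda\cap g^{-1}B_Rg$ are finite, so dominated convergence gives
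$$\eta(\Thin_R(\Gamma_m))=\int_{G/\Lambda}\mu_m\{\Delta:\Delta\cap g^{-1}B_Rg\not\subset Z(G)\}\,d\eta(g\Lambda)\longrightarrow0.$$
This contradicts the choice of the $\Gamma_m$.
\end{proof}

\end{document}
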